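\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand\p{\mathbb{P}}
\newcommand\q{\mathbb{Q}}
\newcommand\Rbb{\mathbb{R}}
\newcommand\Sbb{\mathbb{S}}
\newcommand\Bcal{\mathcal{B}}
\newcommand\Fcal{\mathcal{F}}
\newcommand\res{\restriction}
\newcommand\dom{\operatorname{dom}}
\newcommand\Ht{\operatorname{ht}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\cl{\operatorname{cl}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Top{\operatorname{top}}
\newcommand\CH{\textsf{CH}}
\newcommand\ZFC{\textsf{ZFC}}
\newcommand\PFA{\textsf{PFA}}
\newcommand\BPFA{\textsf{BPFA}}
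\newcommand\MA{\textsf{MA}_{\omega_1}}

\begin{document}

\title[A five element basis without large cardinals]{A five element basis for the uncountable \\ linear orders without large cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any two Aronszajn lines have isomorphic or anti-isomorphic uncountable suborders in a proper forcing extension with no new reals. The posets involved can be iterated over a model of \CH\ without collapsing $\omega_2$. It follows that a five element basis for the uncountable linear orders is consistent relative to \ZFC\ alone, even in the presence of a Kurepa tree. This answers questions of Moore and of Krueger and Moore. We also show that \CH\ is consistent with every Aronszajn line containing a Countryman line, in a strong form which solves a problem of Krueger and Martinez Mendoza. The proofs reduce these problems to adding a copy of $\omega_1$ to a countably compact space built from an Aronszajn tree.
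\end{abstract}

\maketitle

\section{Introduction}

An uncountable linear order is \emph{Aronszajn} if it contains no copy of $\omega_1$, of its converse $\omega_1^*$, or of an uncountable set of reals. It is \emph{Countryman} if its square is covered by countably many chains. Countryman lines are Aronszajn, and the first example was constructed by Shelah \cite{Sh76}. He conjectured the consistency of the statement that every Aronszajn line contains a Countryman line, and this statement is known as \emph{Shelah's conjecture}. Moore \cite{Mo06} derived it from the Proper Forcing Axiom (\PFA). Together with \cite{AS, Ba73}, this showed that under \PFA\ there is a \emph{five element basis}: for every $X \subseteq \Rbb$ of size $\omega_1$ and every Countryman line $C$, one of $X$, $\omega_1$, $\omega_1^*$, $C$, $C^*$ embeds into any given uncountable linear order.

Moore asked whether large cardinals are needed. K\"onig, Larson, Moore, and Veli\v{c}kovi\'c \cite{KLMV} brought the hypothesis below a Mahlo cardinal. Krueger and Moore lowered it to an inaccessible cardinal by means of the following theorem of \ZFC.

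\begin{thm}[\cite{KM}] \label{KM theorem}
Given an Aronszajn line $A$ and a Countryman line $C$, some proper poset forces that $C$ or $C^*$ embeds into $A$.
\end{thm}

Their poset is an iteration which runs until a closure point of a class function is reached, and the proof gives no explicit bound on its size. The inaccessible cardinal provides room to iterate such posets. The resulting model satisfies Aronszajn tree saturation and has no Kurepa trees, so it cannot be obtained from less. They ask in \cite[Section 13]{KM} whether Shelah's conjecture has large cardinal strength, and whether it implies either of these two properties. The first question is still recorded as open in \cite{Po}.

The posets used in these arguments also add reals. Call two linear orders \emph{compatible} if they have uncountable suborders which are isomorphic or anti-isomorphic. Krueger and Martinez Mendoza \cite{KMM} proved that \CH\ is consistent with the compatibility of any two Countryman lines, and asked for the same result for Aronszajn lines \cite[Problem 1]{KMM}.

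We settle these questions by strengthening Theorem \ref{KM theorem}.

\begin{thm} \label{main 1}
For any Aronszajn lines $A$ and $B$, there is a proper poset which adds no reals and forces that $A$ and $B$ are compatible.
\end{thm}

Theorem \ref{KM theorem} follows by taking $B = C$ and then forcing $\MA$, under which a Countryman line embeds into all of its uncountable suborders. The posets in our proof are explicit, and under \CH\ they satisfy an iterable form of the $\omega_2$-chain condition. This makes the inaccessible cardinal unnecessary.

\begin{thm} \label{main 2}
Assume \CH\ and $2^{\omega_1} = \omega_2$. There is a proper $\omega_2$-c.c.\ poset of size $\omega_2$ which forces that there is a five element basis, that \PFA\ holds for posets of size $\omega_1$, and that any two $\omega_1$-dense sets of reals are isomorphic.
\end{thm}

\begin{cor} \label{cor ZFC}
It is a theorem of \ZFC\ that some proper poset of size at most $2^{2^\omega}$ forces that there is a five element basis. In particular, Shelah's conjecture has no large cardinal strength.
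\end{cor}

\begin{cor} \label{cor Kurepa}
If \ZFC\ is consistent, then it is consistent that there is a five element basis, a Kurepa tree, and a non-saturated Aronszajn tree.
\end{cor}

The posets of Theorem \ref{main 1} can also be iterated without adding reals.

\begin{thm} \label{main 3}
Assume \CH\ and $2^{\omega_1} = \omega_2$. There is a proper $\omega_2$-c.c.\ poset which adds no reals and forces the following: for any Aronszajn lines $A$ and $B$ there is a Countryman line $C \subseteq A$ such that $C$ or $C^*$ embeds into $B$. In particular, Shelah's conjecture is consistent with \CH, relative to \ZFC.
\end{thm}

Here $C$ cannot be fixed in advance, because \CH\ rules out a two element basis for the Aronszajn lines (see \cite[Section 1]{KMM}).

Our proofs do not use Theorem \ref{KM theorem}, the results of \cite{Mo06}, coherent trees, or set mapping reflection. The main new ingredient is a space $Y$ whose points assign a direction, left or right, to each node on some level of an Aronszajn tree $T$. Every subtree $Z$ of a finite power of $T$ determines a closed set $F_Z \subseteq Y$, consisting of the assignments which can be realized by branching inside $Z$. These sets have the finite intersection property. We extend them to a maximal filter of closed sets and force a copy of $\omega_1$ along this filter. In the extension, the two lines can be made compatible with either finite or countable conditions.

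The use of maximal filters of closed sets in proper forcing comes from work on the Moore--Mr\'owka problem \cite{Bal, BDFN}. The poset which adds the copy of $\omega_1$ is a version of that of Eisworth and Nyikos \cite{EN}, and our treatment of its properness and iterability adapts theirs. We include the proofs, since we need to control the subtrees of the extension.

\bigskip

\emph{Terminology and notation:}
All trees have height $\omega_1$ and countable levels, and may have several roots. A node of nonzero limit height $\delta$ is assumed to be determined by its predecessors, and is identified with the corresponding cofinal branch of $T \res \delta = \bigcup_{\alpha < \delta} T_\alpha$. The predecessor of $t$ on level $\alpha$ is $t \res \alpha$. Level products are written $S \otimes T$ and $T^{\otimes n}$, where always $n \ge 1$. A \emph{subtree} is an uncountable downwards closed set, and it is \emph{pruned} if each of its nodes has uncountably many extensions in it. Every subtree contains a pruned subtree.

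A \emph{suitable model} is a countable $M \prec H(\theta)$, for a large regular $\theta$, which contains the objects fixed at that point of the discussion. We regard the parameters used to define a poset as coded into it, so that they belong to any model containing the poset. Let $\delta_M = M \cap \omega_1$. We often use the fact that a downwards closed set $Z \in M$ with nodes of all heights below $\delta_M$ is a subtree. A condition is \emph{totally $M$-generic} if it extends a member of $D \cap M$ for each dense set $D \in M$. A poset is \emph{totally proper} if for every suitable $M$, each condition in $M$ has a totally $M$-generic extension. Equivalently, it is proper and adds no reals.

\section{Ordered Trees and Alignments}

In this section we translate compatibility into a statement about trees, and isolate a hypothesis under which it can be forced with finite conditions.

\begin{defn}
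A tree is \emph{ordered} if each level carries a linear order $\prec$, and $s \prec t$ implies $s \res \alpha \preceq t \res \alpha$ for all $\alpha \le \Ht(s)$. For incomparable nodes $s$ and $t$, with $\alpha$ the smaller of their heights, let $\sgn(s,t) = 1$ if $s \res \alpha \prec t \res \alpha$, and $\sgn(s,t) = -1$ otherwise.
\end{defn}

Note that $\sgn(s,t)$ is unchanged when $s$ and $t$ are extended.

Let $A$ be an Aronszajn line. It has size $\omega_1$, so fix an injective enumeration $(a_\xi : \xi < \omega_1)$ of $A$. Partition $\{ a_\xi : \xi \ge \alpha \}$ by putting two points in the same class if no $a_\eta$ with $\eta < \alpha$ lies between them. These classes are convex in $A$. Tagged with $\alpha$, they form level $\alpha$ of an ordered tree $T(A)$ under reverse inclusion. The levels are countable, since an uncountable set whose points are separated by a countable set embeds into $\Rbb$. An uncountable branch would give an $\omega_1$-sequence of points, each of which has all later ones on one side of it, and hence a copy of $\omega_1$ or $\omega_1^*$. So $T(A)$ is an Aronszajn tree.

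\begin{defn}
Let $A$ and $B$ be Aronszajn lines and let $\varepsilon \in \{-1,1\}$. Nodes $(a,b)$ and $(a',b')$ of $T(A) \otimes T(B)$ are \emph{$\varepsilon$-aligned} if $a$ is incomparable with $a'$, $b$ is incomparable with $b'$, and $\sgn(a,a') = \varepsilon \cdot \sgn(b,b')$. A set is \emph{$\varepsilon$-aligned} if any two distinct members of it are.
\end{defn}

We omit $\varepsilon$ when it is understood. Extensions of aligned nodes are aligned. If there is an uncountable aligned set, then $A$ and $B$ are compatible: choosing a point from each of the two classes in each of its nodes gives the graph of a strictly monotone map.

\begin{defn}
An \emph{alignment} of $A$ and $B$ is a triple $(R,\varepsilon,E)$, where $R$ is a pruned subtree of $T(A) \otimes T(B)$, $\varepsilon \in \{-1,1\}$, and $E \subseteq \omega_1$ is a club, with the following property. For every $n$, every subtree $Z$ of $R^{\otimes n}$, and every $\gamma < \omega_1$, there are consecutive elements $\nu < \nu'$ of $E \setminus \gamma$ and $x, z \in Z$ of height $\nu'$ such that $x \res \nu = z \res \nu$, and $x_i$ is $\varepsilon$-aligned with $z_i$ for all $i < n$.
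\end{defn}

The next argument is modeled on the forcing of club isomorphisms along a fast club; see \cite{AS} and \cite[Section 3]{MT}.

\begin{lem} \label{ccc}
If $A$ and $B$ have an alignment, then a c.c.c.\ poset of size $\omega_1$ forces that they are compatible.
\end{lem}

\begin{proof}
Let $(R,\varepsilon,E)$ be an alignment. A condition is a finite aligned set $X \subseteq R$ such that whenever $r, r' \in X$ and $\nu \in E$ is at most the height of both, $r \res \nu$ and $r' \res \nu$ are equal or aligned. The order is reverse inclusion. All singletons are conditions. So once the poset is known to be c.c.c., some condition forces that the union of the generic filter is uncountable, and we force below it.

Let a condition $X_\delta$ be given for each limit point $\delta$ of $E$. Let $x^\delta$ list $\{ r \res \delta : r \in X_\delta, \ \Ht(r) \ge \delta \}$ without repetition. Its entries are pairwise aligned, so the same holds for $x^\delta \res \gamma$ for some $\gamma < \delta$. By pressing down, there is an uncountable set $\Gamma$ on which $\gamma$, $x^\delta \res \gamma$, and $X_\delta \cap (R \res \delta)$ are constant. If the tuples $x^\delta$ are empty, we are done. Otherwise, let $Z$ be the subtree of all tuples lying below $x^\delta$ for uncountably many $\delta \in \Gamma$. Obtain $\nu$, $\nu'$, $x$, and $z$ for $Z$ and $\gamma$, and choose $\delta, \eta \in \Gamma$ with $x < x^\delta$ and $z < x^\eta$. Then $\delta \ne \eta$.

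To see that $X_\delta \cup X_\eta$ is a condition, it suffices to consider $r \in X_\delta$ extending some $x^\delta_i$ and $r' \in X_\eta$ extending some $x^\eta_j$. If $i = j$, their restrictions are equal up to level $\nu$ and aligned from level $\nu'$ on. If $i \ne j$, their restrictions are aligned from level $\gamma$ on, and below $\gamma$ they are restrictions of two members of $X_\delta$.
\end{proof}

\section{The Space of Orientations}

We now introduce the space and the filter which guide the construction of an alignment. In this section and the next two, $T$ is an ordered Aronszajn tree.

\begin{defn}
An \emph{orientation of height $\delta < \omega_1$} is a function $y : T \to \{-1,0,1\}$ such that $y(t) = 0$ if $\Ht(t) < \delta$, and $y(t) = y(t \res \delta) \ne 0$ if $\Ht(t) \ge \delta$. Let $Y$ be the set of all orientations, with the topology inherited from the product $\{-1,0,1\}^T$.
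\end{defn}

Thus an orientation of height $\delta$ amounts to a function from $T_\delta$ to $\{-1,1\}$. We write $Y_{\le \delta}$, $Y_{<\delta}$, and $Y_{>\delta}$ for the sets of points with the indicated heights.

The set $Y_{\le \delta}$ is defined in $\{-1,0,1\}^T$ by requirements on one or two coordinates at a time, so it is compact. It is open in $Y$, being equal to $\{ y : y(t) \ne 0 \}$ for any $t \in T_\delta$. It is metrizable, since its points are determined by the coordinates in $T \res (\delta+1)$. Consequently, $Y$ is first countable and countably compact, and $\Ht : Y \to \omega_1$ is continuous. If $y$ has limit height $\delta > 0$, then the sets
\begin{equation} \label{base}
\{ v \in Y : \beta < \Ht(v) \le \delta, \ v \res X = y \res X \} \qquad (\beta < \delta, \ X \subseteq T_\delta \text{ finite})
\end{equation}
form a neighborhood base at $y$.

Let $\Bcal$ be the base of compact open subsets of $Y$. Only countably many members of $\Bcal$ are contained in a given $Y_{\le \beta}$. All of them therefore belong to any suitable $M$ with $\beta < \delta_M$.

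\begin{defn}
Let $y \in Y$ and let $x \in T^{\otimes n}$ have height $\Ht(y)$. A tuple $z \in T^{\otimes n}$ \emph{realizes $y$ at $x$} if $\Ht(z) < \Ht(y)$ and, for all $i < n$, $z_i$ is incomparable with $x_i$ and $\sgn(z_i,x_i) = y(x_i)$.

For a subtree $Z$ of $T^{\otimes n}$, let $F_Z$ be the set of $y \in Y$ such that whenever $x \in T^{\otimes n}$ has height $\Ht(y)$ and all proper predecessors of $x$ are in $Z$, some member of $Z$ realizes $y$ at $x$.
\end{defn}

\begin{lem} \label{fip}
Each $F_Z$ is closed. The sets $F_Z$, for all subtrees $Z$ of all finite powers of $T$, together with the sets $Y_{>\gamma}$ for $\gamma < \omega_1$, have the finite intersection property.
\end{lem}

\begin{proof}
Let $y \in \cl(F_Z)$, and let $x$ of height $\Ht(y)$ have its proper predecessors in $Z$. Pick $v \in F_Z$ which agrees with $y$ on the entries of $x$. Then $\Ht(v) \le \Ht(y)$, and a member of $Z$ which realizes $v$ at $x \res \Ht(v)$ also realizes $y$ at $x$. So $y \in F_Z$.

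For the second assertion, it suffices to find, for each suitable $M$, a point of height $\delta = \delta_M$ which lies in $F_Z$ for all $Z \in M$. By the compactness of $\{-1,1\}^{T_\delta}$, we need only satisfy the requirements given by finitely many pairs $(Z^j,x^j)$, $j \le k$, where $Z^j \in M$, and $x^j$ has height $\delta$ and has its proper predecessors in $Z^j$. Let $x = (x_i : i < n)$ be the concatenation of the $x^j$. Let $Z$ consist of those tuples $z = (z_i : i < n)$ in $Z^0 \otimes \cdots \otimes Z^k$ such that $z_i = z_l$ whenever $x_i = x_l$. Then $Z \in M$ is downwards closed and contains the proper predecessors of $x$, so it is a subtree.

By \cite{BMR}, any uncountable pairwise disjoint family of finite subsets of $T$ has two members such that each node of one is incomparable with each node of the other. Using $\omega_1 \to (\omega_1,\omega)^2$ and elementarity, we obtain $n+1$ tuples in $Z \cap M$ which are pairwise related in this way. For each $i < n$, at most one of them has its $i$th entry below $x_i$. Hence one of them, say $z$, has $z_i$ incomparable with $x_i$ for all $i < n$. Put $y(x_i) = \sgn(z_i,x_i)$. This is well defined by the choice of $Z$, and any orientation of height $\delta$ with these values meets the given requirements.
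\end{proof}

Fix a maximal filter $\Fcal$ of closed subsets of $Y$ which contains the sets in Lemma \ref{fip}. A subset of $Y$ is \emph{large} if it meets every member of $\Fcal$, and \emph{small} otherwise. By maximality, a closed set is large iff it is in $\Fcal$. By countable compactness, $\Fcal$ is closed under countable intersections, so the small sets form a $\sigma$-ideal. The phrase \emph{almost all} refers to this ideal. For a suitable model $M$, let
$$
\Tr(M) = \bigcap \{ \cl(F \cap M) : F \in \Fcal \cap M \}.
$$

\begin{lem} \label{trace}
Let $M$ be suitable and let $S \in M$ be a subset of $Y$.
\begin{enumerate}
\item $\Tr(M)$ is a nonempty compact set of points of height $\delta_M$, and is contained in every member of $\Fcal \cap M$.
\item If $S$ meets $\Tr(M)$, then $S$ is large.
\item If $\cl(S)$ is large, then $\Tr(M) \subseteq \cl(S \cap M)$.
\end{enumerate}
\end{lem}

\begin{proof}
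The sets $F \cap M$ form a filter base in the compact space $Y_{\le \delta_M}$, and $Y_{>\gamma} \in \Fcal \cap M$ for $\gamma < \delta_M$. This gives (1). A small set in $M$ is disjoint from a member of $\Fcal \cap M$, which gives (2). For (3), we have $\cl(S) \in \Fcal \cap M$, and each point of $\cl(S) \cap M$ is the limit of a sequence from $S$ which belongs to $M$.
\end{proof}

\begin{defn}[cf.\ \cite{EN}]
A \emph{promise} is a set $P$ of pairs $(y,U)$ with $y \in U \in \Bcal$, such that $\dom(P)$ is large. For $s \subseteq Y$, let $P[s] = \{ (y,U) \in P : s \subseteq U \}$. We say that $s$ \emph{keeps} $P$ if $P[s]$ is a promise.
\end{defn}

Observe that $P[s \cup s'] = P[s][s']$, and that subsets of a set which keeps $P$ also keep $P$.

\begin{lem} \label{keep}
If $P$ is a promise, then almost all points have a neighborhood which keeps $P$.
\end{lem}

\begin{proof}
The set $P[\{v\}]$ is the union of the sets $P[V]$, for $V$ in a countable neighborhood base at $v$. So it suffices to show that the set $S$ of those $v$ for which $\{v\}$ does not keep $P$ is small. Suppose that it is large. Choose a dense subset $S_0$ of $S$ with countably many points of each height. For $v \in S_0$, choose $H_v \in \Fcal$ disjoint from $\dom(P[\{v\}])$. Let $H$ be the set of all $y$ such that
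$$
y \in \cl(S_0 \cap Y_{<\Ht(y)}) \quad \text{and} \quad y \in H_v \text{ for all } v \in S_0 \cap Y_{<\Ht(y)}.
$$
If $y_k \to y$ and $\beta < \Ht(y)$, then eventually $\beta < \Ht(y_k) \le \Ht(y)$. It follows that $H$ is closed. If $M$ is a suitable model containing these objects, then $S_0 \cap M = S_0 \cap Y_{<\delta_M}$, so $\Tr(M) \subseteq H$ by Lemma \ref{trace}. Thus $H \in \Fcal$, and there is $(y,U) \in P$ with $y \in H$. Pick $v \in U \cap S_0 \cap Y_{<\Ht(y)}$. Then $y$ lies in both $H_v$ and $\dom(P[\{v\}])$, a contradiction.
\end{proof}

\section{Forcing a Copy of \texorpdfstring{$\omega_1$}{w1}}

In this section we define our first poset and describe how to build totally generic conditions for it.

\begin{defn}
Let $\p = \p(T,\Fcal)$ consist of all pairs $p = (s_p,\Phi_p)$ such that:
\begin{enumerate}
\item $s_p$ is a nonempty compact subset of $Y$ with at most one point of each height, and $\Ht(p)$ denotes the largest of these heights;
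\item $\Phi_p$ is a countable set of pairs $(\gamma,P)$, where $\gamma \le \Ht(p)$, $P$ is a promise, and $s_p \cap Y_{>\gamma}$ keeps $P$.
\end{enumerate}
Let $q \le p$ if $s_q \cap Y_{\le \Ht(p)} = s_p$ and $\Phi_p \subseteq \Phi_q$.
\end{defn}

Under \CH\ we have $|Y| = |\Bcal| = \omega_1$, so $|\p| \le 2^{\omega_1}$.

\begin{lem} \label{extension}
Let $p \in \p$ and let $D \subseteq \p$ be dense. For almost all $v \in Y$:
\begin{enumerate}
\item $(s_p \cup \{v\},\Phi_p)$ is a condition extending $p$;
\item whenever $v \in U \in \Bcal$, there is $q \le p$ in $D$ with $s_q \setminus s_p \subseteq U$.
\end{enumerate}
In particular, $p$ has extensions of arbitrarily large height.
\end{lem}

\begin{proof}
For (1), apply Lemma \ref{keep} to the countably many promises $P[s_p \cap Y_{>\gamma}]$ with $(\gamma,P) \in \Phi_p$, and recall that $Y_{\le \Ht(p)}$ is small. For (2), let $P$ be the set of pairs $(v,U)$ with $v \in U \in \Bcal$ for which no such $q$ exists. If $\dom(P)$ is large, then $(s_p,\Phi_p \cup \{(\Ht(p),P)\})$ is a condition. Extend it to $q \in D$. Then $P[s_q \setminus s_p]$ is nonempty, contrary to the definition of $P$.
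\end{proof}

Let $M$ be suitable and let $\delta = \delta_M$. To build a totally $M$-generic condition, we steer a sequence of conditions by fixing directions along finitely many branches at a time. For the sake of Lemma \ref{iteration condition}, we allow branches which have no upper bound in $T$.

Let $\sigma$ be a finite partial function from the cofinal branches of $T \res \delta$ to $\{-1,1\}$. A point $v \in Y_{<\delta}$ \emph{obeys} $\sigma$ if $v(b \res \Ht(v)) = \sigma(b)$ for all $b \in \dom(\sigma)$. We call $\sigma$ a \emph{constraint} if every $F \in \Fcal \cap M$ contains a point of $M$ which obeys $\sigma$. A point $y \in \Tr(M)$ \emph{supports} $\sigma$ if $\sigma \cup (y \res X)$ is a constraint for every finite $X \subseteq T_\delta$.

Every $y \in \Tr(M)$ supports the finite restrictions of $y \res T_\delta$. Conversely, every constraint $\sigma$ is supported by some point. Indeed, the sets $\{ v \in F \cap M : v \text{ obeys } \sigma \}$ for $F \in \Fcal \cap M$ form a filter base, and any point in the intersection of their closures will do.

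\begin{defn}
Let $\p^M$ be the set of pairs $(p,\sigma)$, where $p \in \p \cap M$ and $\sigma$ is a constraint. Let $(q,\tau) \le (p,\sigma)$ if $q \le p$, $\sigma \subseteq \tau$, and all points of $s_q \setminus s_p$ obey $\sigma$. Put
$$
V(p,\sigma) = \{ v \in Y : \Ht(p) < \Ht(v) \le \delta, \ \sigma \res T_\delta \subseteq v \}.
$$
The \emph{tasks} are the countably many subsets of $\p^M$ defined by the following requirements on $(p,\sigma)$:
\begin{enumerate}
\item[(a)] for a dense open set $D \in M$: $p \in D$;
\item[(b)] for $t \in T_\delta$: $t \in \dom(\sigma)$;
\item[(c)] for $(\gamma,P) \in M$: if $(\gamma,P) \in \Phi_p$, then $(s_p \cap Y_{>\gamma}) \cup V(p,\sigma)$ keeps $P$.
\end{enumerate}
A descending $\omega$-sequence in $\p^M$ is \emph{complete} if it meets each task infinitely often.
\end{defn}

\begin{lem} \label{tasks}
Let $(p,\sigma) \in \p^M$ and let $y$ support $\sigma$. Each of the following can be achieved by some $(q,\tau) \le (p,\sigma)$ with $\tau \setminus \sigma \subseteq y \res T_\delta$:
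\begin{enumerate}
\item $(s_q \setminus s_p) \cup V(q,\tau)$ is contained in a given neighborhood of $y$;
\item $(q,\tau)$ belongs to a given task.
\end{enumerate}
In particular, every task is dense in $\p^M$.
\end{lem}

\begin{proof}
(1) We may assume that the neighborhood has the form \eqref{base}. Let $\tau = \sigma \cup (y \res X)$. By Lemma \ref{extension}(1) and elementarity, some $F \in \Fcal \cap M$ consists of points $v$ of height above $\beta$ for which $q = (s_p \cup \{v\},\Phi_p)$ extends $p$. Take such a $v \in F \cap M$ which obeys $\tau$.

(2) For a task of type (a), choose $v \in M$ which obeys $\sigma$ and satisfies Lemma \ref{extension}(2) for $p$ and $D$. The points of $Y_{\le \Ht(v)}$ which obey $\sigma$ form a neighborhood $U \in \Bcal \cap M$ of $v$. By elementarity, there is $q \le p$ in $D \cap M$ with $s_q \setminus s_p \subseteq U$, and $(q,\sigma)$ is as required. Type (b) is immediate. For type (c), assume $(\gamma,P) \in \Phi_p$. The promise $P[s_p \cap Y_{>\gamma}]$ is in $M$, so by Lemmas \ref{trace}(2) and \ref{keep} it is kept by some neighborhood of $y$. Apply (1) to this neighborhood.
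\end{proof}

\begin{lem} \label{limit}
Let $((p_k,\sigma_k) : k < \omega)$ be complete, and let $y$ be the point of height $\delta$ with $y \res T_\delta \subseteq \bigcup_k \sigma_k$. Then
$$
q = \Big( \bigcup_k s_{p_k} \cup \{y\}, \ \bigcup_k \Phi_{p_k} \Big)
$$
is a totally $M$-generic condition, and $q \le p_k$ and $s_q \setminus s_{p_k} \subseteq V(p_k,\sigma_k)$ for all $k$. Hence $\p$ is totally proper.
\end{lem}

\begin{proof}
The inclusion follows from the definition of the order on $\p^M$. By the tasks of types (a) and (b), the heights of the $p_k$ are cofinal in $\delta$ and the sets $V(p_k,\sigma_k)$ form a neighborhood base at $y$. So $s_q$ is compact. The tasks of type (c) ensure that $s_q \cap Y_{>\gamma}$ keeps $P$ for all $(\gamma,P) \in \Phi_q$. Thus $q$ is a condition below every $p_k$, and it is totally $M$-generic by (a).
\end{proof}

We call $q$ the \emph{limit} of the sequence.

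\section{Forcing an Alignment}

Let $G \subseteq \p$ be generic, and write $\bigcup_{p \in G} s_p = \{ y_\delta : \delta \in E \}$, where $\Ht(y_\delta) = \delta$. Since each $s_p$ is compact, $E$ is a club and $\delta \mapsto y_\delta$ is continuous. The filter $\Fcal$ takes account of subtrees in the ground model only, and we now show that this is enough to handle all subtrees in the extension. The argument is related to the subtree preservation theorems of \cite{Ba85, KM}.

\begin{lem} \label{new subtrees}
In $V[G]$, let $Z$ be a subtree of $T^{\otimes n}$ and let $\gamma < \omega_1$. Then there are $\nu < \nu' < \delta$ in $E \setminus \gamma$, with $\nu$ and $\nu'$ consecutive, and $x, z \in Z$ such that $\Ht(x) = \delta$, $\nu < \Ht(z) < \nu'$, $z \res \nu = x \res \nu$, and $z$ realizes $y_\delta$ at $x$.
\end{lem}

\begin{proof}
Let $p_0$ be a condition of height at least $\gamma$ which forces that $\dot Z$ is a subtree of $T^{\otimes n}$. Fix a suitable $M$ containing $p_0$ and $\dot Z$, let $\delta = \delta_M$, and fix $y \in \Tr(M)$.

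\smallskip

\noindent \emph{Claim.} Let $(p,\sigma) \le (p_0,\varnothing)$ with $\sigma \subseteq y \res T_\delta$, and let $x \in T^{\otimes n}$ have height $\delta$. Then there is $(q,\sigma) \le (p,\sigma)$ such that one of the following holds:
\begin{enumerate}
\item[(i)] $q \Vdash x \notin \dot Z$;
\item[(ii)] for some $z > x \res \Ht(p)$ which realizes $y$ at $x$, $q \Vdash z \in \dot Z$, and $s_q \setminus s_p$ is a nonempty subset of $Y_{>\Ht(z)}$.
\end{enumerate}

\smallskip

Assume that (i) cannot be achieved. Let $W = V(p,\sigma)$, which is a compact open neighborhood of $y$. For $z \in T^{\otimes n}$, say that $U \in \Bcal$ is \emph{safe for $z$} if no $q \le p$ with $s_q \setminus s_p \subseteq U$ forces $z \notin \dot Z$. Let $S_z$ be the union of the sets which are safe for $z$, and put
$$
Z' = \{ z \in T^{\otimes n} : z \text{ is comparable with } x \res \Ht(p) \text{ and } S_z \text{ is large} \}.
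$$
Then $Z' \in M$. Since $p$ forces that $\dot Z$ is downwards closed, $z' \le z$ implies $S_z \subseteq S_{z'}$. So $Z'$ is downwards closed.

Let $\alpha, \beta < \delta$. The set $W \cap Y_{\le \beta}$ belongs to $\Bcal \cap M$. It is safe for $x \res \alpha$, as otherwise elementarity would give a counterexample $q \in M$, and this $q$ would satisfy (i). Therefore $W \cap M \subseteq S_{x \res \alpha}$. Since $y \in \Tr(M)$, it follows that $S_{x \res \alpha}$ meets every member of $\Fcal \cap M$, and so it is large by elementarity. Thus $Z'$ is a subtree in $M$ containing all proper predecessors of $x$.

By Lemma \ref{trace}(1), $y \in F_{Z'}$. Fix $z \in Z'$ which realizes $y$ at $x$. Then $z \in M$, and $z > x \res \Ht(p)$ because $z$ is not below $x$. Let $D$ be the set of conditions of height above $\Ht(z)$ which decide whether $z \in \dot Z$. Choose $F \in \Fcal \cap M$ consisting of points of height above $\Ht(z)$ which satisfy Lemma \ref{extension}(2) for $p$ and $D$. The set $S_z \cap F \in M$ is large, so Lemma \ref{trace}(3) gives a point $v \in S_z \cap F \cap W \cap M$. Choose $U \in \Bcal$ which is safe for $z$ and satisfies
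$$
v \in U \subseteq W \cap Y_{>\Ht(z)} \cap Y_{\le \Ht(v)}.
$$
Then $U \in M$, so there is $q \le p$ in $D \cap M$ with $s_q \setminus s_p \subseteq U$. As $U$ is safe for $z$, $q$ forces $z \in \dot Z$. So (ii) holds, and the claim is proved.

\smallskip

Using the claim and Lemma \ref{tasks}, build a complete sequence below $(p_0,\varnothing)$, with all constraints contained in $y$, in which the claim is applied to each of the countably many $x$ of height $\delta$. Its limit forces $y_\delta = y$. In any generic extension containing this limit, $Z$ has a member $x$ of height $\delta$, and (ii) must have held at the step for $x$. Take $z$ and $p$ from that step, let $\nu = \Ht(p)$, and let $\nu'$ be the next element of $E$.
\end{proof}

\begin{prop} \label{alignment}
Let $A$ and $B$ be Aronszajn lines, and let $T$ be the disjoint union of $T(A)$ and $T(B)$, with $T(A)$ placed first on each level. Then $\p(T,\Fcal)$ forces that $A$ and $B$ have an alignment.
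\end{prop}

\begin{proof}
Work in $V[G]$. For each limit point $\delta$ of $E$, pick $t_\delta \in T(A)$ of height $\delta$. By continuity, there is $\gamma_\delta < \delta$ such that $y_\nu(t_\delta \res \nu) = y_\nu(t_\delta) = y_\delta(t_\delta)$ for all $\nu \in E \cap [\gamma_\delta,\delta]$. Press down, and take the downward closure of uncountably many $t_\delta$ with the same values of $\gamma_\delta$ and $y_\delta(t_\delta)$. After pruning, we have a pruned subtree $R_A$ of $T(A)$ and a sign $\varepsilon_A$ such that for all sufficiently large $\delta \in E$, $y_\delta$ has constant value $\varepsilon_A$ on level $\delta$ of $R_A$. Obtain $R_B$ and $\varepsilon_B$ in the same way. Let $R = R_A \otimes R_B$ and $\varepsilon = \varepsilon_A \varepsilon_B$.

Let $Z$ be a subtree of $R^{\otimes n}$, which we may assume is pruned. View it as a subtree of $T^{\otimes 2n}$ and apply Lemma \ref{new subtrees} with any sufficiently large $\gamma$. Write the $i$th entries of the resulting $x, z \in R^{\otimes n}$ as $(a_i,b_i)$ and $(a_i',b_i')$. Then $\sgn(a_i',a_i) = \varepsilon_A$ and $\sgn(b_i',b_i) = \varepsilon_B$. So $x \res \nu'$ and any extension of $z$ in $Z$ of height $\nu'$ agree at level $\nu$ and are $\varepsilon$-aligned in each entry. Hence $(R,\varepsilon,E)$ is an alignment.
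\end{proof}

\section{Aligned Sets Without New Reals} \label{no reals}

We next give a totally proper substitute for the poset of Lemma \ref{ccc}. It uses subtrees as side conditions, a method of Shelah \cite[Chapter V, Section 6]{Sh98} which was applied to Countryman lines in \cite{KMM}. This section is not needed for Theorem \ref{main 2}. Fix an alignment $(R,\varepsilon,E)$ of $A$ and $B$.

\begin{lem} \label{infinite}
Every subtree $Z$ of $R^{\otimes n}$ contains, on arbitrarily high levels, tuples $x^k$ for $k < \omega$ such that $x^k_i$ and $x^l_i$ are aligned whenever $k \ne l$ and $i < n$.
\end{lem}

\begin{proof}
Assume that $Z$ is pruned. Choose $x^0, z^0 \in Z$ which are aligned in each entry. Given $z^k$, apply the definition of an alignment to the tuples of $Z$ comparable with $z^k$, to get $x^{k+1}, z^{k+1} > z^k$ which are aligned in each entry. Finally, extend the $x^k$ to a common level.
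\end{proof}

\begin{defn}
Let $\q = \q(R,\varepsilon)$ consist of all pairs $p = (w_p,\Psi_p)$ such that:
\begin{enumerate}
\item $w_p \subseteq R$, and the set $e_p$ of heights of its members is closed and has a largest element $\Ht(p)$;
\item $w_p \cap R_\nu$ is aligned for each $\nu \in e_p$, and $r \res \nu \in w_p$ whenever $r \in w_p$ and $\nu \in e_p \cap \Ht(r)$;
\item $\Psi_p$ is a countable set of pruned subtrees of finite powers of $R$, with $R \in \Psi_p$;
\item each $Z \in \Psi_p$ contains infinitely many pairwise disjoint injective tuples with entries in $\Top(p) = w_p \cap R_{\Ht(p)}$.
\end{enumerate}
Let $q \le p$ if $w_q \cap (R \res (\Ht(p)+1)) = w_p$ and $\Psi_p \subseteq \Psi_q$.
\end{defn}

The poset $\q$ is nonempty by Lemma \ref{infinite}, and it has size at most $2^{\omega_1}$.

\begin{lem} \label{Q extension}
Let $p \in \q$, let $u \subseteq \Top(p)$ be finite, and let $\beta > \Ht(p)$. Suppose that $X \subseteq R_\beta$ is aligned and that each member of $X$ extends a member of $u$. Then there is $q \le p$ with $e_q = e_p \cup \{\beta\}$ such that $X$ is the set of nodes of $\Top(q)$ which extend a member of $u$.
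\end{lem}

\begin{proof}
In $\omega$ steps, choose infinitely many tuples as in (4) for each $Z \in \Psi_p$, so that all the chosen tuples are disjoint from $u$ and from each other. Extend each of them to level $\beta$ within its tree $Z$. Let $\Top(q)$ consist of $X$ and the entries of these extensions, and let $\Psi_q = \Psi_p$. Two nodes of $\Top(q)$ which are not both in $X$ extend distinct nodes of $\Top(p)$, so they are aligned.
\end{proof}

\begin{lem} \label{Q works}
$\q$ forces that $R$ has an aligned subset whose heights are unbounded in $\omega_1^V$.
\end{lem}

\begin{proof}
Let $W$ be the union of the $w_p$ for $p$ in the generic filter. By (2), incomparable nodes of $W$ are aligned. Lemma \ref{Q extension}, with $u$ a singleton and $X = \varnothing$, shows by density that $W$ has maximal nodes of arbitrarily large height. These form the required set.
\end{proof}

Let $M$ be suitable and let $\delta = \delta_M$. Define $\q^M$ as the set of pairs $(p,\sigma)$, where $p \in \q \cap M$ and $\sigma$ is a finite set of cofinal branches of $R \res \delta$ which pass through distinct nodes of $\Top(p)$. Let $(q,\tau) \le (p,\sigma)$ if $q \le p$ and $\sigma \subseteq \tau$. The \emph{tasks} are now given by the following requirements:
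\begin{enumerate}
\item[(a)] for a dense open set $D \in M$: $p \in D$;
\item[(b)] for $Z \in M$ and $k < \omega$: if $Z \in \Psi_p$, then $Z$ contains $k$ pairwise disjoint injective tuples with entries in $\sigma \cap R_\delta$.
\end{enumerate}
Complete sequences are defined as before.

\begin{lem} \label{Q limit}
Every task is dense in $\q^M$, and tasks of type (b) can be met by adding members of $R_\delta$ to $\sigma$ without changing $p$. If $((p_k,\sigma_k) : k < \omega)$ is complete, then its limit
$$
\Big( \bigcup_k w_{p_k} \cup \bigcup_k (\sigma_k \cap R_\delta), \ \bigcup_k \Psi_{p_k} \Big)
$$
is a totally $M$-generic condition below every $p_k$. Hence $\q$ is totally proper.
\end{lem}

\begin{proof}
Let $(p,\sigma) \in \q^M$. For type (b), take $k$ tuples as in (4) which avoid the branches in $\sigma$, extend them within $Z$ to level $\delta$, and add their entries to $\sigma$.

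For type (a), we may assume that $\sigma$ is nonempty. List it without repetition as $b = (b_i : i < n)$, and let $u = b \res \Ht(p)$. Let $S$ be the set of $x \in R^{\otimes n}$ comparable with $u$ for which there is no $q \le p$ in $D$ such that $\Ht(q) \le \Ht(x)$ and the entries of $x \res \Ht(q)$ lie in $\Top(q)$. Then $S \in M$ is downwards closed. If $b \res \alpha \notin S$ for some $\alpha < \delta$, there is a witness $q \in M$, and $(q,\sigma)$ meets the task.

Otherwise $S$ is a subtree, and we derive a contradiction. Let $Z \subseteq S$ be pruned, and apply Lemma \ref{infinite} to $Z$ on a level above $\Ht(p)$. The resulting tuples all extend $u$, whose entries are pairwise aligned. So they are injective and pairwise disjoint, and their entries form an aligned set $X$. By Lemma \ref{Q extension}, there is $p' \le p$ with $X \subseteq \Top(p')$. Then $(w_{p'},\Psi_{p'} \cup \{Z\})$ is a condition. Extend it to $q \in D$. Some member of $Z$ has all its entries in $\Top(q)$, contrary to $Z \subseteq S$.

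Finally, consider a complete sequence. The heights of the $p_k$ are cofinal in $\delta$. Any two nodes on level $\delta$ of the limit belong to $\sigma_k$ for all large $k$, and so pass through distinct nodes of $\Top(p_k)$. This gives (2). The tasks of type (b) give (4), and show that this level is nonempty. Those of type (a) give genericity.
\end{proof}

\section{Iterating the Posets}

In this section we recall two iteration theorems and check that $\p$ and $\q$ satisfy their hypotheses.

The first concerns Shelah's \emph{$\omega_2$-properness isomorphism condition}, or $\omega_2$-p.i.c. The following property of a poset $\Sbb$ implies the $\omega_2$-p.i.c., which demands the same only for certain pairs of models.
\begin{enumerate}
\item[$(*)$] Whenever $M$ and $N$ are suitable for $\Sbb$, $h : M \to N$ is an isomorphism which is the identity on $M \cap N$, and $p \in \Sbb \cap M$, there is an $(M,\Sbb)$-generic $q \le p, h(p)$ which forces that $r \in \dot G$ iff $h(r) \in \dot G$, for all $r \in \Sbb \cap M$.
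\end{enumerate}

\begin{thm}[{\cite[Chapter VIII, Section 2]{Sh98}; see also \cite{Ab}}] \label{pic theorem}
Assume \CH\ and $2^{\omega_1} = \omega_2$. Proper posets of size $\omega_1$ have the $\omega_2$-p.i.c. A countable support iteration of length $\omega_2$ of proper $\omega_2$-p.i.c.\ posets of size at most $\omega_2$ is proper, is $\omega_2$-c.c., and has a dense subset of size at most $\omega_2$. Its proper initial segments preserve \CH\ and $2^{\omega_1} = \omega_2$, and each subset of $\omega_1$ in the extension is added by one of them.
\end{thm}

\begin{lem} \label{pic}
$\p$ and $\q$ have the $\omega_2$-p.i.c.
\end{lem}

\begin{proof}
We verify $(*)$ for $\p$. We have $\delta_M = \delta_N$, and $h$ fixes $T$, $\Fcal$, and each node of $T \res \delta_M$. So $h$ fixes each point of $Y \cap M$, and it fixes the countable set $s_r$ for each $r \in \p \cap M$. Since $h(F) \cap N = F \cap M$ for $F \in \Fcal \cap M$, the two models have the same constraints. Thus $(r,\sigma) \mapsto (h(r),\sigma)$ is an isomorphism of $\p^M$ with $\p^N$.

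As tasks are dense, there is a complete sequence $((p_k,\sigma_k) : k < \omega)$ below $(p,\varnothing)$ whose image is also complete. The two limits have the same first coordinate. Taking the union of their second coordinates gives a common extension $q$. It forces that $\dot G \cap M$ is generated by the $p_k$ and $\dot G \cap N$ by the $h(p_k)$, as required.

For $\q$, the map $h$ fixes each $w_r$ and induces an isomorphism of $\q^M$ with $\q^N$, and the previous paragraph applies unchanged.
\end{proof}

The rest of this section is used only for Theorem \ref{main 3}. A \emph{tower} is a continuous $\in$-chain $(N_\xi : \xi \le \alpha)$ of suitable models, where $\alpha < \omega_1$, with $(N_\eta : \eta \le \xi) \in N_{\xi+1}$ for all $\xi < \alpha$. In view of \cite{Mo08}, we cannot expect conditions which are generic for all models of an infinite tower. A poset is \emph{weakly $({<}\omega_1)$-proper} if for every tower and every condition $p \in N_0$, some $q \le p$ forces that $\{ \xi \le \alpha : \dot G \cap N_\xi \text{ is } N_\xi\text{-generic} \}$ has order type $\alpha+1$.

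Let $\Sbb$ be totally proper. An $\Sbb$-name $\dot{\mathbb{T}}$ for a poset satisfies the \emph{iteration condition for $\Sbb$} if the following holds. Suppose that $N_0 \in N_1$ are suitable for $\Sbb * \dot{\mathbb{T}}$, that $g \in N_1$ is an $N_0$-generic filter on $\Sbb \cap N_0$ with a lower bound, and that $\dot p \in N_0$ names a condition of $\dot{\mathbb{T}}$. Then there are names $\dot p_k \in N_0$, for $k < \omega$, such that every $(N_1,\Sbb)$-generic lower bound of $g$ forces that $(\dot p_k : k < \omega)$ is a descending sequence below $\dot p$ which is generic over $N_0[\dot G]$ and has a lower bound.

\begin{thm}[{\cite[Theorem 4]{EN}; see also \cite{DE}}] \label{EN theorem}
Let $(\Sbb_i,\dot{\mathbb{T}}_i : i < \kappa)$ be a countable support iteration. Suppose that each $\dot{\mathbb{T}}_i$ is forced to be totally proper and weakly $({<}\omega_1)$-proper, and satisfies the iteration condition for $\Sbb_i$. Then $\Sbb_\kappa$ is totally proper.
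\end{thm}

\begin{lem} \label{P weak}
$\p$ is weakly $({<}\omega_1)$-proper.
\end{lem}

\begin{proof}
Fix a tower $(N_\xi : \xi \le \alpha)$ and write $\delta_\xi = \delta_{N_\xi}$. Let $I(q)$ be the set of $\xi \le \alpha$ such that $q$ is totally $N_\xi$-generic. Put $K_0 = \bigcup_{\xi \le \alpha} \Tr(N_\xi)$. If $\xi_k$ increases to $\xi$, then any limit of points $y_k \in \Tr(N_{\xi_k})$ lies in $\Tr(N_\xi)$. So $K_0$ is compact. For $\beta > 0$, let
$$
K_\beta = \{ y \in K_0 : y \in \cl(K_{\beta'} \cap Y_{<\Ht(y)}) \text{ for all } \beta' < \beta \}.
$$
These sets are compact and decreasing.

By induction on $\beta$, $K_\beta$ meets $\Tr(N_\xi)$ whenever $\xi \le \alpha$ has the form $\zeta + \omega^\beta$. Indeed, for $\beta' < \beta$ the ordinals of the form $\zeta' + \omega^{\beta'}$ are cofinal in $\xi$. So the points of height $\delta_\xi$ in $\cl(K_{\beta'} \cap Y_{<\delta_\xi})$ form a nonempty compact subset of $\Tr(N_\xi)$, and these sets decrease with $\beta'$.

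\smallskip

\noindent \emph{Claim.} Let $\zeta < \xi \le \alpha$, let $W$ be a neighborhood of $y \in K_\beta \cap \Tr(N_\xi)$, and let $p \in \p \cap N_\xi$. Then there is $q \le p$ of height $\delta_\xi$ such that $s_q \setminus s_p \subseteq W$, $\xi \in I(q)$, and $I(q) \cap (\zeta,\xi]$ has order type at least $\omega^\beta$.

\smallskip

We use induction on $\beta$. The condition $q$ will be the limit of a complete sequence in $\p^{N_\xi}$ below $(p,\varnothing)$, with constraints contained in $y$, which begins with an application of Lemma \ref{tasks}(1) to $W$. If $\beta = 0$, any such sequence works.

If $\beta > 0$, then $\xi$ is a limit ordinal. Choose $\beta_k < \beta$ with $\sum_k \omega^{\beta_k} = \omega^\beta$, and insert the following step after the $k$th task. Let $(r,\sigma)$ be the current pair. Choose $\zeta_k \in (\zeta,\xi)$ with $r \in N_{\zeta_k}$. Since $y \in K_\beta$, there is $\eta_k \in (\zeta_k,\xi)$ such that $U = V(r,\sigma) \cap Y_{\le \delta_{\eta_k}}$ contains a point of $K_{\beta_k} \cap \Tr(N_{\eta_k})$. By the inductive hypothesis, there is $r' \le r$ of height $\delta_{\eta_k}$ such that $s_{r'} \setminus s_r \subseteq U$ and $I(r') \cap (\zeta_k,\eta_k]$ has order type at least $\omega^{\beta_k}$. The parameters of this statement, including $U$ and the tower up to $\eta_k$, are in $N_\xi$. So we may take $r' \in N_\xi$ and continue from $(r',\sigma)$. Since $\eta_k < \zeta_{k+1}$ for all $k$, the claim follows.

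\smallskip

Now let $p \in N_0$. If $\alpha = 0$, apply total properness. Otherwise write $\alpha = \omega^{\beta_1} + \cdots + \omega^{\beta_m}$, with partial sums $0 = \xi_0 < \cdots < \xi_m$. Extend $p$ to a totally $N_0$-generic condition in $N_1$. Apply the claim to the intervals $(\xi_{i-1},\xi_i]$ in turn, choosing the condition in $N_{\xi_i+1}$ when $i < m$. For the final condition $q$, the set $I(q)$ contains $0$ and meets each of these intervals in a set of full order type. So it has order type $\alpha+1$.
\end{proof}

\begin{lem} \label{Q weak}
$\q$ is weakly $({<}\omega_1)$-proper.
\end{lem}

\begin{proof}
We prove more by induction on $\alpha$. Let $(N_\xi : \xi \le \alpha)$ be a tower, $\delta = \delta_{N_\alpha}$, $p \in N_0$, and $(p,\sigma) \in \q^{N_\alpha}$ with $\sigma \subseteq R_\delta$. Then there is $q \le p$ of height $\delta$, with $\sigma \subseteq \Top(q)$, which is totally $N_\xi$-generic for all $\xi \le \alpha$.

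For $\alpha = 0$ this follows from Lemma \ref{Q limit}. If $\alpha = \xi+1$, apply the inductive hypothesis to the restriction of $\sigma$ to level $\delta_{N_\xi}$, take the resulting condition in $N_\alpha$ by elementarity, and apply Lemma \ref{Q limit}.

If $\alpha$ is a limit, let $\alpha_k$ increase to $\alpha$. Construct a descending sequence $(p_k,\sigma_k)$ below $(p,\sigma)$ in $\q^{N_\alpha}$, with $\sigma_k \subseteq R_\delta$, such that $p_k \in N_{\alpha_k+1}$ is totally $N_\xi$-generic for all $\xi \le \alpha_k$. The first term comes from the inductive hypothesis for $\alpha_0$. Given $(p_k,\sigma_k)$, enlarge $\sigma_k$ to $\sigma_{k+1}$ so as to meet the next task of type (b), in a list where each occurs infinitely often. Then apply the inductive hypothesis to the tower $(N_\xi : \alpha_k < \xi \le \alpha_{k+1})$ and the restriction of $\sigma_{k+1}$. Each dense open set in $N_\alpha$ lies in some $N_{\alpha_k}$, so the tasks of type (a) are met automatically. With the intermediate pairs $(p_k,\sigma_{k+1})$ included, the sequence is complete, and its limit is as required.
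\end{proof}

\begin{lem} \label{iteration condition}
If $\Sbb$ is totally proper, then any $\Sbb$-name for a poset of the form $\p(T,\Fcal)$, or of the form $\q(R,\varepsilon)$, satisfies the iteration condition for $\Sbb$.
\end{lem}

\begin{proof}
We treat $\p$. The proof for $\q$ is the same, with $\sigma \cap R_\delta$ in place of $\sigma \res T_\delta$. Let $N_0$, $N_1$, $g$, and $\dot p$ be given. Consider any generic $G \subseteq \Sbb$ containing an $(N_1,\Sbb)$-generic lower bound of $g$. Let $M = N_0[G]$ and $\delta = \delta_M$, and let $\pi : M \to \bar M$ be the transitive collapse. The relations $\in$ and $=$ between the values of names in $N_0$ are decided by $g$. Hence $\bar M$ and the map $\dot a \mapsto \pi(\dot a^G)$, for $\dot a \in N_0$, belong to $V$ and do not depend on $G$.

Transfer $\p^M$ along $\pi$, applying $\pi$ pointwise to branches, and call the result $\bar\p$. This poset is a subset of $H(\omega_1)$. It is definable over $H(\omega_1)$ from $\bar M$, $\pi(T)$, $\pi(\Fcal)$, and $\pi(\p)$, because the definition of $\p^M$ refers to all cofinal branches of $T \res \delta$ and not to $T_\delta$. Since $\Sbb$ adds no reals, $\bar\p$ belongs to $V$ and does not depend on $G$.

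In $V$, choose a descending sequence in $\bar\p$ below $(\pi(\dot p^G),\varnothing)$ which meets infinitely often each of the countably many dense subsets of $\bar\p$ that are definable over $H(\omega_1)$ with parameters in $N_1$. Choose names $\dot p_k \in N_0$ corresponding to its first coordinates. These choices do not depend on $G$.

Now fix $G$ as above and a task of $\p^M$. Whether $(p,\sigma)$ belongs to the task depends only on $(p,\sigma \res T_\delta)$. So the image of the task in $\bar\p$ is a dense set definable over $H(\omega_1)$ from two hereditarily countable parameters: the image of the set of branches $T_\delta$, and the image of the countable set of pairs $(p,\sigma)$ in the task with $\dom(\sigma) \subseteq T_\delta$. These parameters lie in $N_1[G] \cap V = N_1$. Therefore our sequence is the image of a complete sequence in $\p^M$, and Lemma \ref{limit} provides the lower bound.
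\end{proof}

\section{The Main Results}

We now assemble the proofs of the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main 1}]
Force with the poset $\p(T,\Fcal)$ of Proposition \ref{alignment}, and then with $\q(R,\varepsilon)$ for the resulting alignment. Both steps are totally proper, by Lemmas \ref{limit} and \ref{Q limit}. By Lemma \ref{Q works}, the extension contains an uncountable aligned set, so $A$ and $B$ are compatible there.
\end{proof}

For the five element basis we need two known results. The first is essentially due to Todor\v{c}evi\'c \cite[Theorem 2.1.12]{To}; see \cite{Mo09} and \cite[Remark 4.4]{MT} for this formulation.

\begin{thm} \label{minimal}
$\MA$ implies that every Countryman line embeds into each of its uncountable suborders.
\end{thm}

\begin{thm}[\cite{Ba73}] \label{BA}
Assume \CH. Any two $\omega_1$-dense sets of reals can be made isomorphic by a c.c.c.\ poset of size $\omega_1$.
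\end{thm}

\begin{proof}[Proof of Theorem \ref{main 2}]
Define a countable support iteration of length $\omega_2$ which treats three kinds of objects:
\begin{enumerate}
\item for a pair of Aronszajn lines, force with the poset of Proposition \ref{alignment}, and at the next stage with that of Lemma \ref{ccc};
\item for a pair of $\omega_1$-dense sets of reals, force with the poset of Theorem \ref{BA};
\item for a proper poset of size at most $\omega_1$, force with that poset.
\end{enumerate}
By induction, using Theorem \ref{pic theorem} and Lemma \ref{pic}, every intermediate model satisfies \CH\ and $2^{\omega_1} = \omega_2$, and every iterand is a proper $\omega_2$-p.i.c.\ poset of size at most $\omega_2$. So the iteration is proper and $\omega_2$-c.c., and has a dense subset of size $\omega_2$. By the usual bookkeeping, each object coded by a subset of $\omega_1$ in the final model is considered at cofinally many stages.

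An Aronszajn line or an $\omega_1$-dense set of reals in the final model has the same property in every intermediate model containing it. The same is true of a proper poset. Indeed, if it destroyed a stationary subset of some $[\lambda]^\omega$ over an intermediate model, it would destroy this set over the final model, where the set is still stationary. Hence in the final model any two Aronszajn lines are compatible, any two $\omega_1$-dense sets of reals are isomorphic, and \PFA\ holds for posets of size $\omega_1$. In particular, $\MA$ holds.

In this model, let $X \subseteq \Rbb$ have size $\omega_1$, let $C$ be a Countryman line, and let $L$ be an uncountable linear order containing neither $\omega_1$ nor $\omega_1^*$. If $L$ contains an uncountable set of reals, then it contains a copy of an $\omega_1$-dense set. Since $X$ is contained in an $\omega_1$-dense set, $X$ embeds into $L$. Otherwise $L$ is Aronszajn, so it contains a copy of an uncountable suborder of $C$ or of $C^*$. By Theorem \ref{minimal}, it contains a copy of $C$ or $C^*$.
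\end{proof}

\begin{proof}[Proof of Corollary \ref{cor ZFC}]
Let $\kappa = 2^{2^\omega}$. The poset $\mathrm{Col}(\omega_1,2^\omega)$ has size $2^\omega$, and it forces \CH\ and $2^{\omega_1} \le \kappa$. Follow it by $\mathrm{Col}(\omega_2,2^{\omega_1})$, and then by the poset of Theorem \ref{main 2}. Each of the three steps is forced to be proper and of size at most $\kappa$. So their composition is proper and has a dense subset of size at most $\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor Kurepa}]
Apply Theorem \ref{main 2} over the constructible universe, where there is a Kurepa tree $K$. Cardinals are preserved, so $K$ is still a Kurepa tree. If $T$ is an Aronszajn tree of the extension, then so is $T \otimes K$. The sets $T \otimes b$, for $b$ a cofinal branch of $K$, are at least $\omega_2$ many subtrees of $T \otimes K$ with pairwise countable intersections. That is, $T \otimes K$ is not saturated (this observation is from \cite{Ba85}).
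\end{proof}

\begin{proof}[Proof of Theorem \ref{main 3}]
Define a countable support iteration of length $\omega_2$ which treats pairs of Aronszajn lines, forcing for each pair with $\p(T,\Fcal)$ and then with $\q(R,\varepsilon)$. By Theorem \ref{pic theorem} and Lemma \ref{pic}, the iteration is proper and $\omega_2$-c.c., and we can arrange that every pair in the final model is treated. By induction on the length, using Theorem \ref{EN theorem} and Lemmas \ref{P weak}--\ref{iteration condition}, the iteration and all of its initial segments are totally proper. So no reals are added, \CH\ holds in the extension, and any two Aronszajn lines are compatible there.

Let $A$ and $B$ be Aronszajn lines of the extension. Countryman lines exist by \cite{Sh76}, and $A$ is compatible with one, so $A$ contains a Countryman line $C_0$. Since $C_0$ and $B$ are compatible, there is an uncountable $C \subseteq C_0$ such that $C$ or $C^*$ embeds into $B$. This $C$ is Countryman.
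\end{proof}

\section{Open Problems}

The continuum is $\omega_1$ or $\omega_2$ in our models, and the chain condition of our iterations depends on \CH\ holding at all intermediate stages. We do not know how to go further.

\begin{question}
Is Shelah's conjecture consistent with $2^\omega > \omega_2$?
\end{question}

The poset of Lemma \ref{ccc} has size $\omega_1$, but the poset which adds an alignment is larger.

\begin{question}
Does \PFA\ for posets of size $\omega_1$ imply Shelah's conjecture?
\end{question}

Corollary \ref{cor Kurepa} separates the five element basis from Aronszajn tree saturation. Since the bounded proper forcing axiom \BPFA\ implies that there are no Kurepa trees, it does not decide the following.

\begin{question}[\cite{KLMV}]
Is every Aronszajn tree saturated under \BPFA?
\end{question}

\begin{thebibliography}{99}

\bibitem{Ab} U. Abraham, \emph{Proper forcing}, Handbook of Set Theory, Springer, 2010, 333--394.

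\bibitem{AS} U. Abraham and S. Shelah, \emph{Isomorphism types of Aronszajn trees}, Israel J. Math. \textbf{50} (1985), 75--113.

\bibitem{Bal} Z. Balogh, \emph{On compact Hausdorff spaces of countable tightness}, Proc. Amer. Math. Soc. \textbf{105} (1989), 755--764.

\bibitem{BDFN} Z. Balogh, A. Dow, D. H. Fremlin, and P. J. Nyikos, \emph{Countable tightness and proper forcing}, Bull. Amer. Math. Soc. \textbf{19} (1988), 295--298.

\bibitem{Ba73} J. E. Baumgartner, \emph{All $\aleph_1$-dense sets of reals can be isomorphic}, Fund. Math. \textbf{79} (1973), 101--106.

\bibitem{Ba85} J. E. Baumgartner, \emph{Bases for Aronszajn trees}, Tsukuba J. Math. \textbf{9} (1985), 31--40.

\bibitem{BMR} J. E. Baumgartner, J. Malitz, and W. Reinhardt, \emph{Embedding trees in the rationals}, Proc. Nat. Acad. Sci. U.S.A. \textbf{67} (1970), 1748--1753.

\bibitem{DE} A. Dow and T. Eisworth, \emph{CH and the Moore--Mr\'owka problem}, arXiv:1409.0579.

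\bibitem{EN} T. Eisworth and P. Nyikos, \emph{First countable, countably compact spaces and the continuum hypothesis}, Trans. Amer. Math. Soc. \textbf{357} (2005), 4269--4299.

\bibitem{KLMV} B. K\"onig, P. Larson, J. T. Moore, and B. Veli\v{c}kovi\'c, \emph{Bounding the consistency strength of a five element linear basis}, Israel J. Math. \textbf{164} (2008), 1--18.

\bibitem{KMM} J. Krueger and E. Martinez Mendoza, \emph{Countryman lines and the Continuum Hypothesis}, arXiv:2607.23757.

\bibitem{KM} J. Krueger and J. T. Moore, \emph{A virtual five element basis for the uncountable linear orders}, arXiv:2510.03581.

\bibitem{Mo06} J. T. Moore, \emph{A five element basis for the uncountable linear orders}, Ann. of Math. (2) \textbf{163} (2006), 669--688.

\bibitem{Mo08} J. T. Moore, \emph{Aronszajn lines and the club filter}, J. Symbolic Logic \textbf{73} (2008), 1029--1035.

\bibitem{Mo09} J. T. Moore, \emph{A universal Aronszajn line}, Math. Res. Lett. \textbf{16} (2009), 121--131.

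\bibitem{MT} J. T. Moore and S. Todor\v{c}evi\'c, \emph{Forcing axioms and the structure theory of Aronszajn trees}, arXiv:2610.05574.

\bibitem{Po} L. Polymeris, \emph{Countryman basis and club-isomorphisms under $\mathrm{MA}(\omega_1)$}, arXiv:2610.05582.

\bibitem{Sh76} S. Shelah, \emph{Decomposing uncountable squares to countably many chains}, J. Combin. Theory Ser. A \textbf{21} (1976), 110--114.

\bibitem{Sh98} S. Shelah, \emph{Proper and Improper Forcing}, second edition, Springer, 1998.

\bibitem{To} S. Todor\v{c}evi\'c, \emph{Walks on Ordinals and Their Characteristics}, Progress in Mathematics 263, Birkh\"auser, 2007.

\end{thebibliography}

\end{document}
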